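\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\dd}{\mathsf d}
\newcommand{\N}{\mathsf N}
\newcommand{\K}{\mathsf K}
\newcommand{\A}{\mathsf A}
\newcommand{\B}{\mathsf B}
\newcommand{\C}{\mathcal C}
\newcommand{\U}{\mathcal U}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\pf}{\noindent{\em Proof}. }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\begin{center}
{\large\bf Nonlinear Asymptotic Stability and Self-Excited Pulsations of Viscous Gaseous Stars with Radiative Heat Transport and Nuclear Burning}
\end{center}
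\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study spherically symmetric motions of a viscous gaseous star which is heated by nuclear reactions, cooled by radiative diffusion, and bounded by a physical vacuum. Barotropic viscous stars are known to be stable when the adiabatic exponent $\gamma$ lies in $(4/3,2)$. We prove that this fails once the energy equation is included, and we find the stability threshold near $\gamma=4/3$. Consider Eddington's standard model, whose equilibrium is a Lane-Emden solution, with any burning law $\rho^aT^b$, $a,b\ge0$, $3a+b>3/2$. Let $\gamma$ be slightly above $4/3$ and the bulk viscosity of order $\sqrt{3\gamma-4}$. Then there is a critical luminosity, given by an explicit asymptotic formula. Below it, small perturbations generate global strong solutions whose vacuum boundary, density, temperature and velocity converge exponentially. Above it, the star is nonlinearly unstable. At the critical luminosity, exact time-periodic solutions of the free boundary problem bifurcate from the equilibrium. This establishes the Eddington-Ledoux mechanism of stellar pulsation for the nonlinear equations. The instability holds for every radiative equilibrium, including chemically homogeneous stars of constant opacity.
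\end{abstract}

\section{Introduction}
A viscous star which produces and radiates energy, and is surrounded by vacuum, is described by the free boundary problem
\be\label{E}\left\{\begin{aligned}
&\rho_t+\dv(\rho{\bf u})=0&&\text{in }\Omega(t),\\
&\rho({\bf u}_t+{\bf u}\cdot\nabla{\bf u})+\nabla P=\dv\mathfrak T-\rho\nabla\Psi&&\text{in }\Omega(t),\\
&c_v\rho(T_t+{\bf u}\cdot\nabla T)+P\dv{\bf u}=\mathfrak T:\nabla{\bf u}+\eta\Big\{\dv\frac{\nabla T^4}{\kappa\rho}+\rho\epsilon\Big\}&&\text{in }\Omega(t),\\
&\rho=T=0,\quad\mathfrak T{\bf n}=0,\quad\mathcal V(\partial\Omega(t))={\bf u}\cdot{\bf n}&&\text{on }\partial\Omega(t).
\end{aligned}\right.\ee
Here $\rho>0$, ${\bf u}$ and $T>0$ are the density, velocity and temperature, $\mathcal V$ is the normal velocity of the boundary, and $\Psi$ is the Newtonian potential, normalized by $\Delta\Psi=\rho$. The gas is ideal: $P=\rho T$ and $c_v=1/(\gamma-1)$, with $\gamma>1$. The viscous stress and the nuclear energy production are
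\be\label{laws}
\mathfrak T=\nu_1P\Big(\nabla{\bf u}+\nabla{\bf u}^t-\frac23(\dv{\bf u})I_3\Big)+\nu_2P(\dv{\bf u})I_3,\qquad \epsilon=X\rho^aT^b .
\ee
Thus the viscosities are proportional to the pressure, as in the turbulent closure of \cite{SS}, and vanish at the vacuum. The exponents $(a,b)$ are about $(1,4)$ for the proton-proton chain and $(1,18)$ for the CNO cycle. We consider spherically symmetric motions. The opacity $\kappa$ and the fuel abundance $X$ are carried by the fluid: they are given functions of the mass variable $m=\int_0^r\rho\,y^2dy\in[0,M]$. The constant $\eta>0$ measures the luminosity. It is the ratio of the dynamical to the thermal time scale, and is very small in ordinary stars.

For the barotropic law $P=\rho^\gamma$, which replaces the third equation in \eqref{E}, Luo, Xin and Zeng \cite{LXZ1,LXZ2} proved that the Lane-Emden solutions are nonlinearly asymptotically stable for $4/3<\gamma<2$, with constant or degenerate viscosities. Jang and Tice \cite{JT} proved instability for $6/5<\gamma<4/3$. In that model the energy decreases, so the motion of a stable star can only die out. Real stars behave differently, and many of them pulsate. Eddington \cite{Ed} proposed that a star acts as a heat engine if it gains heat while compressed. Ledoux \cite{Le} and Schwarzschild and H\"arm \cite{SH} found by linear computations that nuclear burning drives this engine when the adiabatic exponent is near $4/3$. Since \eqref{E} is an open system, with a flux of energy through it, the energy methods of the barotropic theory do not decide even the stability of its equilibria.

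In this paper we prove both stability and pulsation for \eqref{E}. The condition $\gamma>4/3$ gives nonlinear asymptotic stability if the star is also thermally stable and $\eta$ is small (Theorem \ref{thm2}). Near $\gamma=4/3$, stability is lost at a critical value of $\eta$ proportional to $\nu_2(3\gamma-4)$, and time-periodic solutions appear there (Theorem \ref{thm3}). We verify thermal stability for Eddington's standard model with all the physical burning laws (Theorem \ref{thm4}), so that for this model the results carry no spectral assumption. To our knowledge, these are the first proofs of nonlinear stability, and of self-excited oscillation, for an equilibrium of a heat-conducting gaseous star with a vacuum boundary.

There are three difficulties. First, the heat capacity vanishes at the surface while the luminosity does not. A displacement of the gas therefore forces the equation for the relative temperature by a term of size $d^{-4}$, where $d$ is the distance to the vacuum. We remove this term by factoring out the radiative equilibrium of the displaced star. The system then becomes parabolic in spaces of continuous functions. Second, the limit $\eta\to0$ is singular, and the infinitely many thermal eigenvalues tend to zero together with the pulsation frequency. We separate them by compactness, and compute the pulsating mode from the exact virial and energy balances. Third, the thermal eigenvalue problem is nonlocal and not self-adjoint. We treat it by a multiplier adapted to the negative heat capacity of the star, and by weighted Poincar\'e inequalities with explicit constants.

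We end with other related work. Local existence for barotropic viscous stars with a physical vacuum is proved in \cite{J1,WZZ}. The stability theory was extended to non-isentropic stars without heat conduction in \cite{HLZ} and to white dwarfs in \cite{LWZ}; see \cite{Cao,CLW} for expanding and rotating viscous stars. X.~Liu \cite{Liu1,Liu2} constructed equilibria of a star with heat conduction and a heat source, and proved the stability of expanding solutions. Radiative, reactive gases in one dimension, away from vacuum, are treated in \cite{DZ}. For inviscid stars, solutions which follow a linear oscillation for a long finite time were obtained in \cite{Ma,J2}. The thermal stability problem goes back to Jeans \cite{Je}. Cubic equations like \eqref{cubic} below are familiar from the one-zone models of astrophysics \cite{Ba,Cox}, and formal amplitude equations for pulsating stars are derived in \cite{BG}.

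\section{Main Results}
Throughout, $\kappa$ and $X$ are positive and continuous on $[0,M]$, and
$$a,b\ge0,\qquad \beta:=3a+b\ge1,\qquad \nu_1>0,\qquad\nu_2\ge0,\qquad \nu:=\tfrac43\nu_1+\nu_2 .$$
An {\em equilibrium} is a pair $(\bar\rho,\bar T)$ of continuous functions on $[0,R]$, positive on $[0,R)$ and zero at $R$, such that
\be\label{eq}
\bar P'=-\frac{\bar\rho m}{x^2},\quad Y'=-\frac{\kappa\bar\rho L}{x^2},\quad m'=\bar\rho x^2,\quad L'=\bar\epsilon\bar\rho x^2,\quad m(0)=L(0)=0,
\ee
and $m(R)=M$. Here $\bar P=\bar\rho\bar T$, $Y=\bar T^4$ and $\bar\epsilon=X\bar\rho^a\bar T^b$. Equilibria do not depend on $\gamma,\eta,\nu_1,\nu_2$. By l'H\^opital's rule, $Y/\bar P$ has a positive limit at $R$. It follows that
\be\label{pv}
\bar\rho/\bar T^3,\quad-\bar T'/x,\quad\bar T/(R-x)\quad\text{are positive and continuous on }[0,R].
\ee
In particular, the boundary is a physical vacuum. The functions $g=m/x^3>0$, $g'/x$ and $\mathfrak e=\bar\epsilon/\bar T$ are also continuous on $[0,R]$. We put
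$$L_*=L(R),\qquad I=\int_0^R\bar\rho x^4dx,\qquad\Pi=\int_0^R\bar Px^2dx .$$

The main example is {\em Eddington's standard model} \cite{Ed}, in which $\kappa L/m$ is constant. Let $w$ be the Lane-Emden function of index 3, so that $w''+2w'/x+w^3=0$, $w(0)=1$, $w'(0)=0$, and let $R$ be its first zero. Then
\be\label{edd}
\bar\rho=w^3,\qquad\bar T=w/4,\qquad X=1,\qquad\kappa=m/(64L)
\ee
is an equilibrium for all $a$ and $b$.

We use the equilibrium radius $x$ as the Lagrangian variable. Define
$$\dd f=3f+xf',\qquad\N f=\frac{(\bar Pf)'}{\bar\rho x}=\frac{\bar Tf'}x-gf,\qquad\K f=\frac1Y\int_x^R(-Y')f\,dy,$$
$$\B_\phi f=-\frac1{\bar PYx^2}\Big(\frac{x^2Y^2}{\kappa\bar\rho}\phi f'\Big)',\qquad\B=\B_1 .$$
Let $r=xq(x,t)$ be the position of the particle $x$, and let $v=q_t$. Then $\rho=\bar\rho/J$, where $J=q^2(q+xq_x)$. We write the temperature as
$$T=\bar T\Theta,\qquad\Theta^4=Q\,(1+4\theta),\qquad Q=\K(q^{-4}).$$
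The function $YQ$ satisfies $\kappa^{-1}r^4(YQ)_m=-L$. It is the value of $T^4$ which would carry the equilibrium luminosity through the displaced star. Hence
$$\big(\kappa^{-1}r^4(T^4)_m\big)_m=-4\bar TQ^{-1}\B_{q^4Q^2}\theta-\bar\epsilon\,(1+4\theta).$$
Set $\Sigma=xq^3J^{-1}(v/q)_x$ and $\Lambda=3v/q+\Sigma=\dv{\bf u}$. Problem \eqref{E} becomes
\be\label{lag}\left\{\begin{aligned}
&q_t=v,\\
&v_t=-q^2\N\Big[\frac\Theta J\Big(1-\nu_2\Lambda-\frac43\nu_1\Sigma\Big)\Big]+4\nu_1\frac{\bar T\Theta\Sigma}{x^2q}-\frac g{q^2},\\
&c_v\frac{\Theta_t}\Theta+\Lambda=\nu_2\Lambda^2+\frac43\nu_1\Sigma^2+\frac\eta\Theta\Big\{-\frac4Q\B_{q^4Q^2}\theta+\mathfrak e\big(J^{-a}\Theta^b-1-4\theta\big)\Big\}.
\end{aligned}\right.\ee

Let $\C=C[0,R]$, with norm $\|\cdot\|$. The spaces
$$E=\{f\in\C:\bar Tf'/x\in\C\},\qquad D_1=\{f\in\C:\dd f\in E\},$$
$$D_2=\{f\in\C:\B f\in\C,\ x^2Y^2f'/\bar\rho\to0\text{ as }x\to0,R\}$$
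carry their natural norms. Put $\mathscr D=D_1\times D_1\times D_2$, $\mathscr X=D_1\times\C\times\C$ and $\U=(q-1,v,\theta)$.

\begin{defi}
A strong solution is a solution $\U\in C([0,t_1);\mathscr D)\cap C^1([0,t_1);\mathscr X)$ of \eqref{lag} such that $t^\alpha\U\in C^\alpha_{loc}([0,t_1);\mathscr D)$ for some $\alpha\in(0,1)$. The equilibrium is called
\begin{enumerate}
\item[1)] {\em nonlinearly asymptotically stable} if there are $\varepsilon_0,c,C>0$ such that each $\U(0)$ with $\|\U(0)\|_{\mathscr D}\le\varepsilon_0$ generates a unique global strong solution, and
\be\label{decay}\|\U(t)\|_{\mathscr D}+\|\U_t(t)\|_{\mathscr X}\le Ce^{-ct}\|\U(0)\|_{\mathscr D},\qquad t\ge0;\ee
\item[2)] {\em nonlinearly unstable} if there is a nonzero strong solution on $(-\infty,0]$ which tends to $0$ in $\mathscr D$ as $t\to-\infty$.
\end{enumerate}
\end{defi}
A small strong solution satisfies \eqref{E} pointwise. Its temperature is comparable to the distance to the boundary $R(t)=Rq(R,t)$, so the physical vacuum persists. The estimate \eqref{decay} gives exponential decay of $|R(t)-R|$ and of the supremum over $x$ of $|\rho/\bar\rho-1|+|T/\bar T-1|+|\nabla{\bf u}|$.

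To linearize \eqref{lag}, write $q=1+\xi$ and
$$\vartheta=\theta-\K\xi,\qquad\mathcal H=-4\B\theta+\mathfrak e\,(b\vartheta-a\,\dd\xi-4\theta).$$
Thus $\vartheta$ is the relative variation of the temperature. The linearized operator is
\be\label{L}
\mathcal L(\xi,v,\theta)=\Big(v,\ \ \N(\dd\xi+\nu\dd v-\vartheta)+4g(\xi+\nu_1v),\ \ \K v+c_v^{-1}(\eta\mathcal H-\dd v)\Big).
\ee
For $\sigma,z\in\mathbb C$, define $\mathcal M(\sigma,z):D_1\times D_2\to\C\times\C$ by
\be\label{M}
\mathcal M(\sigma,z)(\xi,\theta)=\begin{pmatrix}\sigma^2\xi-\N\{(1+\nu\sigma)\dd\xi-\vartheta\}-4(1+\nu_1\sigma)g\xi\\ z(c_v\vartheta+\dd\xi)-\mathcal H\end{pmatrix}.
\ee
Then $\sigma$ is an eigenvalue of $\mathcal L$ if and only if $\mathcal M(\sigma,\sigma/\eta)$ has a nontrivial kernel. We call $z$ a {\em thermal eigenvalue} if $\mathcal M(0,z)$ has a nontrivial kernel. This is the classical problem of secular stability, in which the star stays in hydrostatic balance. The equilibrium is {\em thermally stable at $\gamma$} if it has no thermal eigenvalue with $\re z\ge0$.

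\begin{thm}\label{thm1}
Let $\gamma>1$ and $\eta>0$. If $\mathcal L$ has no eigenvalue with $\re\sigma\ge0$, the equilibrium is nonlinearly asymptotically stable. If it has an eigenvalue with $\re\sigma>0$, the equilibrium is nonlinearly unstable.
\end{thm}

\begin{thm}\label{thm2}
Let $\gamma>4/3$ and $\nu_2>0$. An equilibrium which is thermally stable at $\gamma$ is nonlinearly asymptotically stable for all sufficiently small $\eta$. Moreover, thermal stability at $4/3$ implies thermal stability at every $\gamma>4/3$ close enough to $4/3$.
\end{thm}

Our main theorem describes how stability is lost. Set
\be\label{om}
\delta=3-c_v=\frac{3\gamma-4}{\gamma-1},\qquad\omega_0=\sqrt{\frac{\delta\,\Pi}I},\qquad\eta_0=\frac{9\,\Pi^2\,\nu_2\,\delta}{\beta IL_*}.
\ee

\begin{thm}\label{thm3}
Fix an equilibrium, $\nu_1>0$ and $K>1$. There is $\gamma_1>4/3$ such that, whenever
$$4/3<\gamma<\gamma_1\qquad\text{and}\qquad K^{-1}\le\nu_2/\sqrt{3\gamma-4}\le K,$$
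there are numbers $\eta_c$ and $\omega_c$ with the following properties. The ratios $\eta_c/\eta_0$ and $\omega_c/\omega_0$ tend to $1$ as $\gamma\to4/3$, uniformly in $\nu_2$, and:
\begin{enumerate}
\item[(i)] For $\eta_c<\eta\le K\eta_0$, the operator $\mathcal L$ has a pair of non-real eigenvalues with positive real part, and the equilibrium is nonlinearly unstable.
\item[(ii)] Suppose that $z=0$ is not a thermal eigenvalue. Then there are smooth functions $\eta(\varepsilon)$, $\omega(\varepsilon)$ near $\varepsilon=0$, with $\eta(0)=\eta_c$ and $\omega(0)=\omega_c$, such that \eqref{lag} with $\eta=\eta(\varepsilon)$ has a strong solution of period $2\pi/\omega(\varepsilon)$ in time. Its vacuum boundary is
$$R(t)=R\big(1+\varepsilon\cos(\omega(\varepsilon)t)+O(\varepsilon^2)\big).$$
\item[(iii)] Suppose that the equilibrium is thermally stable at $4/3$. Then it is nonlinearly asymptotically stable for $0<\eta<\eta_c$.
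\end{enumerate}
\end{thm}

\begin{thm}\label{thm4}
(i) Eddington's standard model \eqref{edd} is thermally stable at $4/3$ whenever $\beta>3/2$. Hence all three conclusions of Theorem \ref{thm3} hold for it. If $\beta=1$, it is thermally stable at every $\gamma>4/3$.

(ii) If $a\le b<a+26$, there is an equilibrium for every mass $M$ and all positive constants $\kappa$ and $X$. Hence Theorem \ref{thm3}(i) applies to chemically homogeneous stars of constant opacity.
\end{thm}

\begin{rmk}
For \eqref{edd} one has $\bar P=\bar\rho^{4/3}/4$. The results for this model therefore also hold with the viscosities $\nu_i\rho^{4/3}/4$, which have the power form considered in \cite{LXZ2}. Indeed, $\mathcal L$ is unchanged, and the viscous terms in \eqref{lag} are only multiplied by $J^{-1/3}\Theta^{-1}$.

We do not determine the direction of the bifurcation or the stability of the periodic solutions. We do not verify thermal stability for the stars in Theorem \ref{thm4}(ii). Non-radial motions, such as convection, are not considered.
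\end{rmk}

\section{Proof of Theorem \ref{thm1}}
We show that \eqref{lag} is a fully nonlinear parabolic equation in $\mathscr X$. The continuous norms are needed because $\dd v$ is a derivative of top order at the vacuum, and $\theta'/x$ is one at the center.

\subsection{Degenerate diffusion operators}
Besides $\B$, we use
$$\A f=-\frac{(\bar Px^4f')'}{\bar\rho x^4},\qquad\A_1f=-\frac1{\bar Px^2}\Big(\frac{\bar P^2x^2}{\bar\rho}f'\Big)'.$$
Direct computation with \eqref{eq} gives
\be\label{Nd}\N\dd=-\A-3g,\qquad\dd\N=-\A_1-\bar\rho.\ee
Each of the three operators has the form $\mathsf Lf=-\mathsf m^{-1}(\mathsf kf')'$. Its domain consists of the $f\in\C$ for which $\mathsf Lf\in\C$ and $\mathsf kf'$ vanishes at both ends. Results like the next lemma are known for degenerate operators \cite{An}. We give a proof by Davies' method of exponential weights \cite{Da}.

\begin{lem}\label{lem1}
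Let $\mathsf L$ be $\A$, $\A_1$ or $\B$. Its domain is dense and compactly embedded in $\C$, and its spectrum lies in $[0,\infty)$. For $|\lambda|$ large and $|\arg\lambda|\le3\pi/4$,
\be\label{sec}|\lambda|\,\|f\|+\|\mathsf Lf\|\le C\|(\lambda+\mathsf L)f\|.\ee
Moreover, $\lambda(\lambda+\mathsf L)^{-1}$ converges strongly to the identity as $|\lambda|\to\infty$ in this sector.
\end{lem}
\pf By \eqref{pv}, the weights $(\mathsf m,\mathsf k)$ vanish at $R$ to orders $(3,4)$, $(4,5)$ and $(8,5)$, respectively. At $0$ they vanish to equal orders. In the variable $y=\int_0^x\sqrt{\mathsf m/\mathsf k}\in(0,\ell)$, with $\ell<\infty$, we therefore have $\mathsf Lf=-\varpi^{-1}(\varpi f_y)_y$. Here $\varpi=\sqrt{\mathsf m\mathsf k}$ is comparable to $y^{j_0}(\ell-y)^{j_1}$ with $j_0,j_1>0$. Let $d(y)=\min\{y,\ell-y\}$. Integration from the nearer endpoint gives
\be\label{fy}|f_y|\le Cd(y)\|\mathsf Lf\|.\ee
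This proves compactness. Functions with compactly supported $C^1$ flux $\varpi f_y$ are dense in $\C$. The kernel of $\mathsf L$ consists of the constants, and its range of the functions with $\int F\varpi\,dy=0$. So $\lambda+\mathsf L$ is Fredholm of index zero, and integration by parts locates the spectrum.

Let $F=(\lambda+\mathsf L)f$, $h=|\lambda|^{-1/2}$ and $\phi=e^{-c|y-y_0|/h}$. Multiply by $\phi^2\bar f\varpi$ and integrate. If $c$ is small, the term containing $\phi_y$ is absorbed, and
$$\int\phi^2\big(|f|^2+h^2|f_y|^2\big)\varpi\,dy\le Ch^4\|F\|^2\int\phi^2\varpi\,dy.$$
Suppose that $d(y_0)\ge c_1h$. The last integral is at most $C(c_1)h\varpi(y_0)$, and $\varpi$ is comparable to $\varpi(y_0)$ for $|y-y_0|\le c_1h/2$. The Sobolev inequality on this interval gives $|f(y_0)|\le C(c_1)h^2\|F\|$. On each of the two remaining intervals, \eqref{fy} bounds the oscillation of $f$ by $Cc_1^2(\|f\|+h^2\|F\|)$. Choosing $c_1$ small proves \eqref{sec}. The last assertion follows from \eqref{sec} and density. \qed

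\begin{lem}\label{lem2}
(i) $E$ is a Banach algebra containing $g$. The maps $\N:E\to\C$ and $\dd:D_1\to E$ are isomorphisms, $\K:\C\to E$ is bounded, and $3\|f\|\le\|\dd f\|$.

(ii) $D_1$ is the domain of $\A$. The maps $f\mapsto f'/x$ on $D_1$ and $f\mapsto f'/(x\bar T^4)$ on $D_2$ are bounded into $\C$. In particular $D_1,D_2\subset E$. The map $(\phi,f)\mapsto\B_\phi f$ is bounded from $E\times D_2$ to $\C$.

(iii) The Lipschitz norms of $\K f$, $\N^{-1}f$ and $\N^{-1}(gf)$ are at most $C\|\dd f\|$.
\end{lem}
\pf Let $\K_P$ be defined as $\K$, with $\bar P$ in place of $Y$. Then
$$\N^{-1}(gf)=-\K_Pf,\qquad(\K f)'=-\frac{Y'}Y(\K f-f),\qquad\dd^{-1}h=\frac1{x^3}\int_0^xy^2h\,dy,$$
and $(\dd^{-1}h)'=x^{-4}\int_0^xy^3h'dy$. Together with \eqref{pv}, these formulas give (i). If $\dd f$ is bounded, then $f'$ is bounded near $R$, so $\K f-f=O(R-x)$. The same holds for $\K_P$, and (iii) follows. The bounds on $f'$ in (ii) follow by integrating $\A f$ and $\B f$ from the nearer endpoint, and then \eqref{Nd} identifies the domain of $\A$. Finally,
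$$\B_\phi f=\phi\,\B f-\frac{x^2\bar T^6}{\kappa\bar\rho^2}\cdot\frac{\bar T\phi'}x\cdot\frac{f'}{x\bar T^4},$$
and every factor is continuous. \qed

\subsection{Resolvent estimates}
Let $\mathcal S=\{\sigma:|\arg\sigma|\le2\pi/3\}\cup\{0\}$.

\begin{lem}\label{lem3}
For $\sigma\ne-1/\nu$ and all $z$, the operators $\mathcal M(\sigma,z)$ and $\sigma-\mathcal L:\mathscr D\to\mathscr X$ are Fredholm of index zero. There is $\sigma_0$ such that
\be\label{res}|\sigma|\,\|\U\|_{\mathscr X}+\|\U\|_{\mathscr D}\le C_\eta\|(\sigma-\mathcal L)\U\|_{\mathscr X}\qquad\text{for }\sigma\in\mathcal S,\ |\sigma|\ge\sigma_0.\ee
For fixed $\nu_1$, the number $\sigma_0$ is uniform when $\eta$, $\nu_2$, $c_v$ and $1/c_v$ are bounded.
\end{lem}
\pf The proof has two steps.

{\em Step 1. The Fredholm property}. Replace the unknown $\xi\in D_1$ by $h=(1+\nu\sigma)\dd\xi-\theta\in E$. The embeddings of $D_1$ and $D_2$ in $\C$ are compact. So, up to a compact operator, $\mathcal M$ is
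$$(h,\theta)\mapsto\Big(-\N h,\ \ (4\B+1)\theta+\frac{z+a\mathfrak e}{1+\nu\sigma}\,h\Big).$$
This map is triangular and invertible. The equation $(\sigma-\mathcal L)\U=(F_1,F_2,F_3)$ reduces to an equation for $\mathcal M(\sigma,\sigma/\eta)$ by the substitution $v=\sigma\xi-F_1$. Hence $\sigma-\mathcal L$ also has index zero.

{\em Step 2. The estimate}. Let $|F|$ be the norm of $(F_1,F_2,F_3)$ in $\mathscr X$. We have $\xi=(v+F_1)/\sigma$. Put $k=\N^{-1}v\in E$. By \eqref{Nd}, $k$ is in the domain of $\A_1$ and $\dd v=-\A_1k-\bar\rho k$. Also,
$$\N^{-1}(gv)=gk-\N^{-1}\big((\bar Tg'/x)k\big)=O(\|k\|).$$
Applying $\N^{-1}$ to the second equation, we obtain
$$\|(\sigma+\nu\A_1)k\|\le C\big(\|k\|+\|\theta\|+|\sigma|^{-1}\|\dd v\|+|F|\big).$$
By \eqref{sec}, $\|\dd v\|\le C(\|\theta\|+|F|)$ for large $|\sigma|$. The third equation now gives $\|(c_v\sigma+4\eta\B)\theta\|\le C(\|\theta\|+|F|)$. Using \eqref{sec} again, we get
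$$|\sigma|\,\|\theta\|+\eta\|\B\theta\|+\|\dd v\|\le C|F|\qquad\text{for }|\sigma|\ge\sigma_0,$$
with $C$ and $\sigma_0$ uniform as stated. In particular $\|\N\theta\|\le C_\eta|F|$. The second equation then gives
$$\|(\sigma+\nu\A)v\|\le C|\sigma|^{-1}\|\A v\|+C_\eta|F|,$$
and a last use of \eqref{sec} proves \eqref{res}. \qed

Consequently $\mathcal L$ is sectorial, with dense domain $\mathscr D$. By the analytic Fredholm theorem, its spectrum in $\mathcal S$ consists of finitely many eigenvalues of finite multiplicity.

\subsection{Global existence and instability}
We use the following results; see \cite[Sections 8.1, 9.1 and 9.3]{Lu}, and \cite{DL} for (c).

\begin{lem}\label{lem4}
Let $\mathscr D$ be densely embedded in $\mathscr X$. Let $\mathcal F$ be a smooth map from a neighborhood of $(\eta_*,0)$ in $\mathbb R\times\mathscr D$ to $\mathscr X$, with $\mathcal F(\eta,0)=0$. Suppose that $\mathcal L=\mathcal F_{\U}(\eta_*,0)$ is sectorial with domain $\mathscr D$.
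\begin{enumerate}
\item[(a)] If the spectrum of $\mathcal L$ lies in $\{\re\sigma<0\}$, then small data in $\mathscr D$ generate unique global strong solutions of $\U_t=\mathcal F(\eta_*,\U)$, and \eqref{decay} holds.
\item[(b)] If the spectrum in $\{\re\sigma>0\}$ is nonempty and has positive distance from $i\mathbb R$, there is a nonzero backward solution which tends to $0$ in $\mathscr D$ as $t\to-\infty$.
\item[(c)] Suppose that $\pm i\omega_*\ne0$ are simple isolated eigenvalues which cross $i\mathbb R$ with nonzero speed as $\eta$ varies, and that $ij\omega_*$ is in the resolvent set for all integers $j\ne\pm1$. Let $\U_*$ be an eigenvector for $i\omega_*$. Then there is a smooth family $(\eta(\varepsilon),\omega(\varepsilon),\U_\varepsilon)$, starting at $(\eta_*,\omega_*,0)$, of $2\pi/\omega(\varepsilon)$-periodic solutions of $\U_t=\mathcal F(\eta(\varepsilon),\U)$. They are H\"older continuous with values in $\mathscr D$, and $\U_\varepsilon=\varepsilon\re(e^{i\omega(\varepsilon)t}\U_*)+O(\varepsilon^2)$.
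\end{enumerate}
\end{lem}

By Lemma \ref{lem2}, the functions $q,J,Q,\Theta,\Sigma,\Lambda\in E$ and $\Sigma/x^2,\ \B_{q^4Q^2}\theta\in\C$ depend analytically on $\U$ near $0\in\mathscr D$. Furthermore,
$$\theta_t=(1+4\theta)\big\{\Theta_t/\Theta+Q^{-1}\K(q^{-5}v)\big\}.$$
So \eqref{lag} has the form $\U_t=\mathcal F(\eta,\U)$, with $\mathcal F$ analytic into $\mathscr X$, $\mathcal F(\eta,0)=0$ and $\mathcal F_\U(\eta,0)=\mathcal L$. Theorem \ref{thm1} follows from Lemmas \ref{lem3} and \ref{lem4}. \qed

\section{Nonlinear Asymptotic Stability and Pulsations}
In this section we prove Theorems \ref{thm2} and \ref{thm3}. As $\eta\to0$, an eigenvalue $\sigma$ either stays of order $\eta$, and then yields a thermal eigenvalue, or its mode becomes adiabatic. This is Lemma \ref{lem5}. Near $\gamma=4/3$ the only adiabatic mode which is not damped is the uniform dilation $\xi=1$. Lemma \ref{lem6} computes its eigenvalues. The constant $\nu_1$ is fixed throughout.

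\begin{lem}\label{lem5}
Consider a sequence of parameters $(\gamma_n,\nu_{2,n},\sigma_n)\to(\gamma,\nu_2,\sigma)$, with $\gamma>1$ and $\sigma_n,z_n\in\mathcal S$. Assume that either $\sigma=0$, or $z_n/\sigma_n>0$ for all $n$. Let
$$\mathcal M(\sigma_n,z_n)(\xi_n,\theta_n)=(\mu_n,0),\qquad\mu_n\in\mathbb C,$$
with $(\dd\xi_n,\theta_n,\mu_n)$ bounded in $\C\times\C\times\mathbb C$. Then a subsequence converges in this space to some $(\dd\xi,\theta,\mu)$ with $\xi\in D_1$, and one of the following holds:
\begin{enumerate}
\item[(a)] $z_n\to z$, $\theta\in D_2$ and $\mathcal M(\sigma,z)(\xi,\theta)=(\mu,0)$;
\item[(b)] $|z_n|\to\infty$, $c_v\vartheta+\dd\xi=0$, and
\be\label{ad}\sigma^2\xi+(\gamma+\nu\sigma)\A\xi+(3\gamma-4+3\nu_2\sigma)g\xi=\mu.\ee
\end{enumerate}
\end{lem}
\pf We omit the index $n$ on $c_v$ and $\nu$. Applying $\N^{-1}$ to the first equation gives
\be\label{h}
(1+\nu\sigma_n)\dd\xi_n=\theta_n+h_n,\qquad h_n=-\K\xi_n+\N^{-1}\{\sigma_n^2\xi_n-4(1+\nu_1\sigma_n)g\xi_n-\mu_n\}.
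\ee
By Lemma \ref{lem2}(iii), we may assume that $h_n$ and $\K\xi_n$ converge in $\C$. Substitute \eqref{h} in the second equation:
\be\label{th}
(\zeta_n+4\B)\theta_n=z_n\Big(c_v\K\xi_n-\frac{h_n}{1+\nu\sigma_n}\Big)+O(1),\qquad\zeta_n=z_n\Big(c_v+\frac1{1+\nu\sigma_n}\Big).
\ee
If $z_n$ is bounded, then $\theta_n$ is bounded in $D_2$, hence precompact in $\C$.

Suppose that $|z_n|\to\infty$. The ratio $\zeta_n/z_n$ has a nonzero limit, and $|\arg\zeta_n|\le3\pi/4$ for large $n$. This is clear if $\sigma=0$. If $z_n/\sigma_n>0$, it holds because the argument of $\sigma_n/(1+\nu\sigma_n)$ lies between $0$ and $\arg\sigma_n$. By Lemma \ref{lem1} and \eqref{th}, $\theta_n$ converges, and the limit satisfies $c_v\vartheta+\dd\xi=0$.

In both cases $\dd\xi_n$ converges by \eqref{h}. In case (a), $\B\theta_n$ converges too, so $\theta\in D_2$, and \eqref{h} gives $\dd\xi\in E$. In case (b), the limit of \eqref{h} reads
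$$(\gamma+\nu\sigma)\dd\xi=\N^{-1}\{\sigma^2\xi-4(1+\nu_1\sigma)g\xi-\mu\}\in E.$$
By \eqref{Nd}, this is \eqref{ad}. \qed

Write $[f]=\int_0^R\bar Px^2f\,dx$ and $\langle f\rangle=\int_0^R\bar\rho x^4f\,dx$. Integration by parts gives $\langle\N f\rangle=-3[f]$ and $\langle g\xi\rangle=[\dd\xi]$. From \eqref{eq} we also have
\be\label{flux}\bar Px^2(\B\theta+\mathfrak e\theta)=\Big(L\theta+\frac{LY}{Y'}\theta'\Big)'.\ee
Hence a solution of $\mathcal M(\sigma,z)(\xi,\theta)=(\mu,0)$ satisfies the virial and energy balances
\begin{align}
I\mu&=\sigma^2\langle\xi\rangle+3\nu_2\sigma[\dd\xi]-[3\vartheta+\dd\xi],\label{vir}\\
z[3\vartheta+\dd\xi]&=z\delta[\vartheta]+\int_0^R(b\vartheta-a\,\dd\xi)\,dL-4L_*\theta(R).\label{en}
\end{align}

\begin{lem}\label{lem6}
Let $\sigma,z\in\mathcal S$, and let $\varrho=|\sigma|+|z|^{-1}+|\delta|+\nu_2$ be small. Then the problem
\be\label{bord}\mathcal M(\sigma,z)(\xi,\theta)=(\mu,0),\qquad\langle\xi\rangle=I\ee
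has a unique solution $(\xi,\theta,\mu)\in D_1\times D_2\times\mathbb C$, holomorphic in $(\sigma,z)$ in the interior of this region. As $\varrho\to0$, we have $\|\dd\xi-3\|+\|\theta\|\to0$ and
\be\label{disp}
I\mu=I\sigma^2+9\Pi\nu_2\sigma\,(1+o(1))+\Pi\delta\,(1+o(1))+\frac{\beta L_*}z\,(1+o(1)).
\ee
The operator $\mathcal M(\sigma,z)$ has a nontrivial kernel if and only if $\mu=0$. A simple zero of $\sigma\mapsto\mu(\sigma,\sigma/\eta)$ is a simple eigenvalue of $\mathcal L$.
\end{lem}
\pf By Lemma \ref{lem3}, the map $(\xi,\theta,\mu)\mapsto(\mathcal M(\xi,\theta)-(\mu,0),\langle\xi\rangle)$ is Fredholm of index zero. Take $\varrho_n\to0$, and solutions of the first equation in \eqref{bord} with $(\dd\xi_n,\theta_n,\mu_n)$ bounded. By Lemma \ref{lem5}(b), any limit satisfies $\frac43\A\xi=\mu$ and $3\vartheta+\dd\xi=0$. Since $\langle\A\xi\rangle=0$, we get $\mu=0$. So $\xi$ is constant, $\vartheta=-\xi$ and $\theta=0$.

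In particular the limit is zero if $\langle\xi_n\rangle\to0$. It follows that, for small $\varrho$,
$$\|\dd\xi\|+\|\theta\|+|\mu|\le C|\langle\xi\rangle|$$
for all such solutions. This gives unique solvability of \eqref{bord}, a uniform bound, and the stated convergence. Inserting $\dd\xi\to3$, $\vartheta\to-1$ and $\theta\to0$ in \eqref{vir} and \eqref{en} proves \eqref{disp}.

The same bound shows that the kernel of $\mathcal M$ is spanned by the solution of \eqref{bord} if $\mu=0$, and is trivial otherwise. Solving the extended system with a general right-hand side, we find that $\mathcal M^{-1}$ is a holomorphic operator plus $1/\mu$ times a holomorphic operator of rank one. At a simple zero of $\mu$, the resolvent of $\mathcal L$ therefore has a simple pole with a residue of rank one. \qed

\noindent{\em Proof of Theorem \ref{thm2}}. Suppose that $\eta_n\to0$ and that $\sigma_n$ are eigenvalues with $\re\sigma_n\ge0$. They are bounded, by Lemma \ref{lem3}. Normalize the eigenfunctions by $\|\dd\xi_n\|+\|\theta_n\|=1$, and apply Lemma \ref{lem5} with $z_n=\sigma_n/\eta_n$. In case (a) we have $\sigma=0$ and obtain a thermal eigenvalue with $\re z\ge0$, which is excluded. In case (b) we have $\xi\ne0$, and \eqref{ad} gives
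\be\label{quad}
\sigma^2\langle|\xi|^2\rangle+(\gamma+\nu\sigma)\int_0^R\bar Px^4|\xi'|^2dx+(3\gamma-4+3\nu_2\sigma)\langle g|\xi|^2\rangle=0.
\ee
This quadratic equation for $\sigma$ has positive coefficients, so $\re\sigma<0$, a contradiction. Theorem \ref{thm1} now gives the first assertion.

For the second, let $\gamma_n\downarrow4/3$, and let $z_n$ be thermal eigenvalues with $\re z_n\ge0$. By Lemma \ref{lem5}(a) and the hypothesis, $|z_n|\to\infty$. The thermal problem does not involve $\nu_2$, so we may use \eqref{disp} with $\sigma=\nu_2=0$. It gives $\Pi\delta_nz_n+\beta L_*=o(\delta_n|z_n|+1)$. This is impossible when $\re z_n\ge0$. \qed

\noindent{\em Proof of Theorem \ref{thm3}}. Rescale by
$$\hat\sigma=\frac\sigma{\omega_0},\qquad\hat\nu=\frac{9\Pi\nu_2}{I\omega_0},\qquad\hat\eta=\frac{\beta L_*\eta}{I\omega_0^3}=\hat\nu\,\frac\eta{\eta_0}.$$
Then $\hat\nu$ lies in a fixed compact subset of $(0,\infty)$, and we consider $0<\hat\eta\le K\hat\nu$. With $z=\sigma/\eta$, formula \eqref{disp} becomes
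\be\label{cubic}
\frac{\sigma\mu}{\omega_0^3}=\mathcal P(\hat\sigma)+o\big(|\hat\sigma|^2+|\hat\sigma|+|\hat\eta|\big),\qquad\mathcal P(\hat\sigma)=\hat\sigma^3+\hat\nu\hat\sigma^2+\hat\sigma+\hat\eta.
\ee
For $0\le\hat\eta<\hat\nu$, all nonzero roots of $\mathcal P$ have negative real part. For $\hat\eta\ge\hat\nu$ there are one negative root and a simple non-real pair $\hat\sigma_\pm(\hat\eta)$. We have $\re\hat\sigma_\pm>0$ for $\hat\eta>\hat\nu$, and
\be\label{cross}\hat\sigma_\pm(\hat\nu)=\pm i,\qquad\re\frac{d\hat\sigma_+}{d\hat\eta}(\hat\nu)=\frac1{2(1+\hat\nu^2)}>0.\ee

{\em Step 1. The pulsating mode}. Fix $c_0>0$ so small that $\hat\sigma_+$ continues to $\hat\eta\ge(1-c_0)\hat\nu$ as a simple root in the interior of $\mathcal S$, with increasing real part on $|\hat\eta-\hat\nu|\le c_0\hat\nu$. Consider a small fixed complex neighborhood of the curve
$$\{(\hat\sigma_+(\hat\eta),\hat\eta):(1-c_0)\hat\nu\le\hat\eta\le K\hat\nu\}.$$
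On it, $\sigma,z\in\mathcal S$, $|\sigma|$ is of order $\omega_0$, and $|z|$ is of order $\omega_0^{-2}$. So Lemma \ref{lem6} applies, and $\sigma\mu/\omega_0^3-\mathcal P\to0$ uniformly as $\gamma\to4/3$. By Cauchy's estimates, the first derivatives tend to zero as well.

Rouch\'e's theorem gives exactly one zero $\hat\sigma_*(\hat\eta)$ near $\hat\sigma_+(\hat\eta)$. It is simple, and $\hat\sigma_*-\hat\sigma_+\to0$ in $C^1$. By \eqref{cross}, $\re\hat\sigma_*$ vanishes at exactly one value $\eta=\eta_c$, where it changes from negative to positive with nonzero derivative. Let $i\omega_c=\omega_0\hat\sigma_*$ at this value. Then $\eta_c/\eta_0\to1$ and $\omega_c/\omega_0\to1$. Theorem \ref{thm1} now gives (i).

{\em Step 2. There are no other fast modes}. Let $\gamma_n\downarrow4/3$, $\hat\nu_n\to\hat\nu$ and $\hat\eta_n\to\hat\eta$. Let $\sigma_n$ be eigenvalues with $\re\sigma_n\ge0$ and $|\sigma_n|/\eta_n\to\infty$. We claim that $\hat\eta\ge\hat\nu$ and that every limit point of $\hat\sigma_n$ is $\hat\sigma_\pm(\hat\eta)$.

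By Lemmas \ref{lem3} and \ref{lem5}(b), each limit point $\sigma$ of $\sigma_n$ satisfies \eqref{quad} with $\gamma=4/3$, $\nu_2=0$ and $\xi\ne0$. If $\xi$ is not constant, then $\re\sigma<0$ because $\nu_1>0$. So $\xi$ is constant and $\sigma=0$. Thus Lemma \ref{lem6} applies, and the right-hand side of \eqref{cubic} vanishes at $\hat\sigma_n$.

It follows that $\hat\sigma_n$ is bounded. No subsequence tends to zero. Otherwise $\hat\sigma_n+\hat\eta_n=o(|\hat\sigma_n|+\hat\eta_n)$, which is impossible when $\re\hat\sigma_n\ge0$. So every limit point is a nonzero root of $\mathcal P$ in the closed right half-plane. This proves the claim.

{\em Step 3. Conclusion}. At $\eta=\eta_c$, the eigenvalues $\pm i\omega_c$ are simple and cross the imaginary axis transversally. Since $\omega_c/\eta_c\to\infty$, Step 2 shows that $ij\omega_c$ is not an eigenvalue for any $|j|\ge2$, if $\gamma_1$ is close to $4/3$. The hypothesis in (ii) says that $0$ is not an eigenvalue. By Lemma \ref{lem3}, these points are in the resolvent set. By Lemma \ref{lem6}, the eigenfunction has $\xi(R)\ne0$, and we normalize it by $\xi(R)=1$. Lemma \ref{lem4}(c) gives (ii).

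Finally, assume thermal stability at $4/3$. For any sequence of eigenvalues with $\re\sigma_n\ge0$ and $\gamma_n\downarrow4/3$, Lemma \ref{lem5}(a) forces $|\sigma_n|/\eta_n\to\infty$. By Step 2, if $\gamma_1$ is close to $4/3$, an eigenvalue with $\re\sigma\ge0$ can occur only for $\hat\eta\ge(1-c_0)\hat\nu$, and it must be $\omega_0\hat\sigma_*$ or its conjugate. These have negative real part for $\eta<\eta_c$. Theorem \ref{thm1} gives (iii). \qed

\section{Proof of Theorem \ref{thm4}}
\subsection{Estimates for the Lane-Emden solution}
Consider \eqref{edd}, and set
$$n=\beta+3,\qquad V=-xw'/w,\qquad U=xm'/m,\qquad W=xL'/L.$$
Since $m=-x^2w'$ and $L'=4^{-b}x^2w^n$, we have $V(0)=0$, $U(0)=W(0)=3$, and
\be\label{UVW}xV'=V(U+V-1),\qquad xU'=U(3-U-3V),\qquad xW'=W(3-W-nV).\ee

\begin{lem}\label{lem7}
On $(0,R)$ one has $xV'\ge V$, $\ W\ge3-\frac35nV$ and $\ U\ge3-\frac95V$.
\end{lem}
\pf By \eqref{UVW}, $j=U+V$ satisfies $xj'=(j-1)(2-j)+2(V-1)^2$ and $j(0)=3$. Hence $j\ge2$, which is the first inequality.

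Next, $h=U+3V-3$ satisfies $xh'+(U-V)h=2UV$ and $h(0)=0$, so $h\ge0$. Also $W\le U$, because $L'/m'$ is nonincreasing. Therefore
$$U+V-1=\tfrac23U+\tfrac13h\ge\tfrac23W.$$
The function $\Xi=W+\frac35nV-3$ then satisfies
$$x\Xi'+W\Xi=\tfrac35nV\big(U+V-1-\tfrac23W\big)\ge0 .$$
So $(L\Xi)'\ge0$, and $\Xi\ge0$. The same argument with $n=3$, for which $W=U$, gives the last inequality. \qed

For $f$ on $[0,R]$, let $\tilde f=f-L_*^{-1}\int f\,dL$, and put
$$\Var f=\int_0^R|\tilde f|^2dL,\qquad\mathcal D(f)=\int_0^R\frac{xL}{4V}|f'|^2dx .$$
We use the test function method for one-dimensional Poincar\'e inequalities (cf.~\cite{CW}).

\begin{lem}\label{lem8}
For Lipschitz functions $f$,
\be\label{poin}\Var f\le\frac1n\int_0^R\frac{x^2|f'|^2}V\,dL,\qquad\Var f\le\frac3{\beta+2}\,\mathcal D(f).\ee
\end{lem}
\pf Let $\phi>0$ be a function of $L\in(0,L_*)$ with $\phi_{LL}<0$. The function $S=\int_0^x\tilde f\,dL$ belongs to $H^1_0(0,L_*)$. Expanding $\int\phi^2|(S/\phi)_L|^2dL\ge0$, first for compactly supported $S$, gives
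$$\int\frac{-\phi_{LL}}\phi|S|^2dL\le\int|S_L|^2dL=\Var f.$$
Since $\Var f=-\int f'\bar S\,dx$, the Cauchy-Schwarz inequality yields
\be\label{barta}\Var f\le\int_0^R\frac\phi{-(\phi_L)'}|f'|^2dx.\ee
For $\phi=xL'$ we have $\phi_L=3-nV$. With $xV'\ge V$, this proves the first inequality.

For the second, let $Z=L^{2/3}$, $Z_*=Z(R)$ and $\phi=L(Z_*-Z)$. Then $-(\phi_L)'=\frac53Z'$. Put $\psi=xZ'/(4V)=ZW/(6V)$. By \eqref{UVW} and Lemma \ref{lem7},
$$\frac{x\psi'}\psi=4-\frac W3-U-(n+1)V\le-\frac45(n-1)V.$$
That is, $\psi'\le-\frac15(n-1)Z'$. Integrating over $(x,R)$ gives $Z_*-Z\le5\psi/(n-1)$. Inserting this in \eqref{barta} proves the second inequality. \qed

\subsection{Thermal stability}
Let $\mathcal M(0,z)(\xi,\theta)=0$ with $\re z\ge0$. We show that $(\xi,\theta)=0$.

{\em Step 1. Reduction}. Introduce
$$p=\vartheta-\dd\xi,\qquad s=3\vartheta+\dd\xi,\qquad\chi=p+4\xi.$$
Here $p$ is the relative variation of the pressure, and $s$ is the variation of the entropy when $\gamma=4/3$. The first equation in \eqref{M} is $\N p=4g\xi$. Since $Y/\bar P$ is constant, this means $p=-4\K\xi$. Hence $p$ and $\chi$ are Lipschitz, and $s=4\vartheta-p=4\theta\in D_2$. Using $-x\bar P'/\bar P=4V$ and $\dd\xi=(s-3p)/4$, we obtain
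\be\label{chi}xp'=4V\chi,\qquad x\chi'+(3-4V)\chi=s.\ee
In particular $\chi=O(R-x)$. By \eqref{vir}, $[s]=0$. By \eqref{flux}, the second equation in \eqref{M} is
\be\label{seq}
z\bar Px^2\Big(s-\frac\delta4(s+p)\Big)=-\Big(Ls-\frac{xL}{4V}s'\Big)'+\Big(\frac{b-a}4s+\frac\beta4p\Big)L'.
\ee

{\em Step 2. The energy identity}. Let $\gamma=4/3$, so that $\delta=0$. Multiply \eqref{seq} by the complex conjugate of $\tilde s$ and integrate. On the left, the constant $s-\tilde s$ drops out because $[s]=0$. On the right, $s$ and $p$ may be replaced by $\tilde s$ and $\tilde p$, because $\int\tilde s\,dL=0$. This removes the uniform dilation of the star, which carries the negative heat capacity. Since
$$\re\int\bar{\tilde s}\,(L\tilde s)'dx=\tfrac12\Var s+\tfrac12L_*|\tilde s(R)|^2,$$
we obtain
\be\label{key}
\re z\,[|s|^2]+\mathcal D(s)\le\frac{b-a-2}4\Var s+\frac\beta4\re\int_0^R\tilde p\,\bar{\tilde s}\,dL.
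\ee

{\em Step 3. The response of the pressure}. By \eqref{chi}, $s'=x\chi''+(4-4V)\chi'-4V'\chi$. Multiply by $-L\bar\chi$ and integrate by parts. The boundary terms vanish, because $\chi'$ is bounded and $\chi=O(R-x)$. Using $xL''=(2-nV)L'$, we get
$$\int xL|\chi'|^2dx+\frac{\beta-1}2\int V|\chi|^2dL+2\int V'L|\chi|^2dx=-\re\int L\bar\chi s'dx.$$
The right-hand side is at most $2\int x^{-1}VL|\chi|^2dx+\frac12\mathcal D(s)$. Since $xV'\ge V$, it follows that $(\beta-1)\int V|\chi|^2dL\le\mathcal D(s)$. The first inequality in \eqref{poin} and \eqref{chi} then give
\be\label{varp}\Var p\le\frac{16}n\int V|\chi|^2dL\le\frac{16}{(\beta+3)(\beta-1)}\,\mathcal D(s).\ee

{\em Step 4. Conclusion}. Let $\beta>3/2$. Then
$$k=\frac\beta{\sqrt{(\beta+3)(\beta-1)}}<1,\qquad\tau=\sqrt{\frac3{\beta+2}}<1.$$
Since $b-a\le\beta$, the estimates \eqref{key}, \eqref{poin} and \eqref{varp} give
$$\mathcal D(s)\le\Big(\frac{\max\{\beta-2,0\}}4\,\tau^2+k\tau\Big)\mathcal D(s).$$
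For $\beta\le2$ the factor is $k\tau<1$. For $\beta>2$ it equals
$$\tfrac34-\tau^2+k\tau<\tfrac34-\tau^2+\tau\le1.$$
Hence $\mathcal D(s)=0$, and $[s]=0$ forces $s=0$. Then \eqref{seq} gives $p=0$. So $\vartheta=\dd\xi=0$, and $(\xi,\theta)=0$.

Now let $\beta=1$ and $\gamma>4/3$, so that $0<\delta<3$. In this case $L'$ is a positive multiple of $\bar Px^2$, and $\tilde s=s$. By \eqref{chi}, $\bar Px^2s=(x^3\bar P\chi)'$, and therefore $[p\bar s]=-4[V|\chi|^2]\le0$. Multiply \eqref{seq} by $\bar s$ and integrate. The coefficient of $z$ is real and nonnegative. As in \eqref{key}, the real part of the right-hand side is at most $-\mathcal D(s)$, since $b-a\le1$. So $s=0$. Then \eqref{seq} reads $(z\delta+\mathfrak e)p=0$ with $\mathfrak e>0$, and $p=0$. This proves part (i). \qed

\subsection{Chemically homogeneous stars}
We prove part (ii) by shooting. Take $X=1$ and a constant $\kappa>0$. Solve \eqref{eq} from $\bar P(0)=Y(0)=1$, for as long as $\bar P$ and $Y$ are positive. Since $b\ge a$, the rate $\bar\epsilon=\bar P^a\bar T^{b-a}$ decreases outward. So does $dY/d\bar P=\kappa L/m$. Hence $\Phi=Y-\bar P\,dY/d\bar P$ increases outward, starting from $1-\kappa$.

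Let $\mathcal A$ be the set of $\kappa$ for which $\Phi$ becomes positive. It is open and contains $(0,1)$. Let $\mathcal B$ be the set of $\kappa$ for which $Y$ reaches zero at a finite radius with $\bar P>0$. The two sets are disjoint, because $Y\ge\Phi$. With $Y$ as the independent variable, \eqref{eq} reads
$$x_Y=-\frac{x^2Y^{1/4}}{\kappa\bar PL},\qquad\bar P_Y=\frac m{\kappa L},\qquad m_Y=-\frac{x^4}{\kappa L},\qquad L_Y=\bar P^aY^{(b-a)/4}m_Y.$$
This system is continuous up to $Y=0$ and smooth in the unknowns, so $\mathcal B$ is open.

Rescale $x$ by $\kappa^{-1/2}$, and $m,L$ by $\kappa^{-3/2}$. In the limit $\kappa\to\infty$ we get $\bar P\equiv1$, and $Z=\bar T^5$ solves
$$\Delta Z+\tfrac54Z^{(b-a-1)/5}=0,\qquad Z(0)=1.$$
This is a Lane-Emden equation with exponent less than $5$, so $Z$ has a finite zero. By continuous dependence, $\mathcal B$ contains all large $\kappa$. Thus some $\kappa$ belongs to neither set.

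For this $\kappa$ we have $\Phi\le0$, which gives $Y\le\kappa\bar P$ and $-\bar T'\ge m/(4x^2)$. Suppose that the solution exists for all $x$. Then $\bar T\ge m/(4x)$, and
$$m'\ge x^2\bar T^3/\kappa\ge m^3/(64\kappa x).$$
So $m$ blows up at a finite radius, a contradiction. Hence the solution ends at a finite $R$. The functions $m$ and $L$ stay bounded, because $mm'=-x^4\bar P'$ and $\bar\epsilon\le1$. Since $Y\le\kappa\bar P$, we must have $Y(R)=0$. Since $\kappa\notin\mathcal B$, also $\bar P(R)=0$. The ratio $Y/\bar P$ has a positive limit, so $\bar\rho(R)=0$, and we have an equilibrium.

Finally, multiply masses by $c_1$, lengths by $c_2$ and temperatures by $c_1/c_2$. This gives another equilibrium, in which $\kappa X$ is multiplied by $c_1^{2-a-b}c_2^\beta$. The equations for $\bar\rho$ and $\bar T$ involve the constants $\kappa$ and $X$ only through their product. As $\beta\ne0$, both $M$ and $\kappa X$ can be prescribed. \qed

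\end{document}
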